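\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremcorollary}{Corollary}[theorem]
\newtheorem{lemma}{Lemma}[subsection]
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\SSS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\fA}{\mathfrak A}
\newcommand{\sC}{\mathsf C}
\newcommand{\sE}{\mathsf E}
\newcommand{\sK}{\mathsf K}
\newcommand{\sL}{\mathsf L}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\sW}{\mathsf W}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\one}{\mathbf1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
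\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nG}[1]{[\![#1]\!]}

\title{Dyson Equations at High Energy:\\[3pt]
Local Law and Quantum Diffusion at Fixed Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider $H=-\Delta+V$ on $L^2(\R^3)$, where $V$ is a smooth isotropic
Gaussian potential of arbitrary fixed strength. At a high energy $k^2$, the
resolvent of $H$ is shown to agree locally with the solution of the
self-consistent Dyson equation, for $\im z$ down to any negative power of $k$.
Consequently, almost surely, no eigenfunction of high energy is concentrated
within a distance from the origin that is polynomial in the energy. We also
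determine the disorder-averaged position of a wave packet with momentum $k$.
At times of order $k^3$ it is that of a particle whose direction performs
Brownian motion on the sphere. At all longer times, up to any power of $k$,
it is Gaussian, with an explicit diffusion constant of order $k^5$.
\end{abstract}

\section{Introduction}
Let $W$ be white noise on $\R^3$, let $v$ be a single-site profile, and put
\begin{equation}\label{eq:H}
H=-\Delta+V,\qquad V(x)=\sigma\int v(x-a)\dd W(a).
\end{equation}
The Dyson equation associated with $H$ reads
\begin{equation}\label{eq:dyson}
\Sigma_0(z)=\SSS[R_\mu(z)],\qquad R_\mu(z)=(-\Delta-z-\Sigma_0(z))^{-1},
\qquad \SSS[Z]=\sigma^2\int v_aZv_a\dd a,
\end{equation}
where $v_a$ is multiplication by $v(x-a)$. Karpeshina \cite{Ka} constructed
its solution and showed that at energy $k^2$ the self-energy has size $1/k$.
Her results are deterministic. The question behind them is whether
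\eqref{eq:dyson} describes the random operator $H$ near the real axis, and
whether $H$ behaves as a conductor at high energy however large $\sigma$ is.

Much is known when the coupling is small and the energy is fixed. Spohn
\cite{Sp} and Erd\H{o}s and Yau \cite{EY} derived the linear Boltzmann
equation. Erd\H{o}s, Salmhofer, and Yau \cite{ESY} and Hern\'andez \cite{He}
obtained diffusion in the continuum for times exceeding the mean free time by
a small power. On the lattice, Black, Drogin, and Hern\'andez \cite{BDH2}
reached a larger power by means of self-consistent equations. A recent preprint
of OpenAI \cite{OAI} reports absolutely continuous spectrum for the weakly
disordered lattice model. Building on it, Yang and Yin \cite{YY} prove a local
law on polynomial scales, and Gao \cite{Gao} proposes a proof of diffusion at
fixed weak disorder, again on the lattice.

High energy is a different regime. After rescaling the wavelength to one, the
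potential becomes $k^{-2}V(x/k)$, whose correlation length diverges. The mean
free time is of order $k$, but a collision turns the momentum only by an angle
of order $1/k$. About $k^2$ collisions are therefore needed before any
deflection is seen. For classical particles, this accumulation of grazing
collisions was analyzed by Kesten and Papanicolaou \cite{KP} and by Komorowski
and Ryzhik \cite{KR}. Bal, Komorowski, and Ryzhik \cite{BKR} treated waves in
a regime where they follow classical rays. For \eqref{eq:H} with $\sigma$
fixed, we know of no earlier result that reaches the time $k^3$.

This paper contains two results, both valid for every $\sigma>0$.
\begin{enumerate}
\item \textbf{The local law:} between unit balls, $(H-z)^{-1}$ equals
$R_\mu(z)$ up to an error $O(k^{-1-1/12})$, for $z=k^2+i\tau$ with $\tau$ as
small as any power of $1/k$.
\item \textbf{Transport:} the position of a fast wave packet is governed by
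the linear Landau equation at times of order $k^3$, and by the heat equation
at all longer polynomial times.
\end{enumerate}

We switch on the potential along a Brownian flow while lowering $\im z$. This
method comes from von Soosten and Warzel \cite{SW}; see \cite{DY,YauYin} for
band matrices and \cite{OAI,YY} for the Anderson model. The last two works
control the two-point function as a quadratic form and use it to improve a
fourth moment of the resolvent, and our argument has the same outline.
Schatten norms of resolvent blocks were used by Lai and Yang \cite{LY}. The
a priori bound at the scale of the mean free time follows
\cite{BDH1,BDH2}.

The new difficulty is that a unit ball carries about $k^2$ propagation
directions. Resolvent entries become large matrices, and observables no longer
commute with the potential. Replacing an operator norm by a Hilbert--Schmidt
norm costs more than any small parameter at our disposal. Two devices deal with
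this. First, the Cayley transform of $H$ gives an exact evolution equation for
the two-point function in which every error contains a commutator with
\emph{each} of the two observables; see \eqref{eq:drift}. This includes the
non-self-adjoint transport part and identifies the Boltzmann resolvent on all
scales. Second, two Schatten moments of different orders satisfy a closed pair
of differential inequalities whose coefficients do not depend on the number of
directions; see \eqref{eq:alpha1} and \eqref{eq:alpha2}.

Section~\ref{sec:not} fixes the notation, and Section~\ref{sec:main} states
the results. The proofs are in Section~\ref{sec:proofs}. There,
Sections~\ref{sub:flow}--\ref{sub:mart} set up the flow and estimate its noise,
Section~\ref{sub:boltz} derives the Boltzmann equation, Section~\ref{sub:local}
proves the local law, and Section~\ref{sub:space} passes to $\R^3$.
Section~\ref{sub:tech} supplies a matrix It\^o inequality. The appendices
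contain the calculations with the free resolvent.

\section{Notation and assumptions}\label{sec:not}
We assume that
\begin{equation}\label{eq:v}
0\le v\in C_c^\infty(\R^3),\qquad v\text{ is radial},\qquad v\not\equiv0,
\qquad\sigma>0.
\end{equation}
Almost surely $V$ grows at most logarithmically, so $H$ is essentially
self-adjoint on $C_c^\infty$ \cite[Theorem~X.38]{RS}. In the proofs we absorb
$\sigma$ into $v$. The support radius of $v$ affects only constants, and we
take it to be less than $1$.

We write $\one_a$ for the indicator of $B(a,1)$, $p=-i\nabla$, and
$\widehat v(q)=\int e^{-iq\cdot x}v(x)\dd x$. Inner products are linear in the
second argument. For operators, $\|\cdot\|_n$ is the Schatten norm and
$\ip YZ=\tr Y^*Z$. An exponent $\gamma\ge3$ is fixed, and
\begin{equation}\label{eq:range}
k^{-\gamma}\le\tau\le1/k,\qquad \eps=k^{-1/12},\qquad r_0=k^{9/10}.
\end{equation}
Constants in $\lesssim$ and $O(\cdot)$ may depend on $v,\sigma,\gamma$. The
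letter $\vartheta$ stands for a quantity $O(k^{-c_0})$, with an absolute
$c_0>0$ that may decrease finitely many times. We fix $\delta>0$ much smaller
than these $c_0$, and write $X\prec Y$ for $X\lesssim k^{C\delta}Y$ with an
absolute $C$. An event holds \emph{with overwhelming probability} if its
complement has probability $O_n(k^{-n})$ for every $n$.

Most of the work is done on $\TT=(\R/L\mathbb Z)^3$, where
$k^{2\gamma+10}\le L\le k^{2\gamma+12}$. The \emph{energy shell} is
$\TT\times\mathbb S^2$ with the measure $(k/16\pi^2)\dd x\dd\omega$, which
defines the norm of functions $f(x,\omega)$. Put
\begin{equation}\label{eq:S0}
\Gamma=\frac{k}{16\pi^2}\int|\widehat v(k\omega-k\omega')|^2\dd\omega',\qquad
\sS_0f(\omega)=\frac{k}{16\pi^2\Gamma}
\int|\widehat v(k\omega-k\omega')|^2f(\omega')\dd\omega'.
\end{equation}
Then $\Gamma\asymp1/k$, and $\sS_0$ is a symmetric Markov operator with steps
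of size $\asymp1/k$. Its eigenvalue $\lambda_l$ on spherical harmonics $Y_l$ is
proportional to $\int(v*v)(r)j_l(kr)^2r^2\dd r$, where $j_l$ is the spherical
Bessel function. Hence $\lambda_l\ge0$, and $\lambda_l$ is exponentially small
for $l\ge10k$. Expansion of the Legendre polynomial near $1$ gives
$1-\lambda_l\asymp l^2/k^2$ for $l\le10k$. Define
\[
\cA=\operatorname{span}\{e^{iQ\cdot x}Y_l(\omega):
|Q|\le1/r_0,\ \lambda_l\ge\eps^{1/4}\},
\]
with $Q$ in the dual lattice. On functions with frequencies $|Q|\le1/r_0$, let
$\sS$ be $\sS_0$ composed with the projection onto $\cA$, and set
\[
\sC=1-\sS,\qquad \sT=(k/\Gamma)\,\omega\cdot\nabla_x,\qquad
\Lambda=(r_0^2|Q|^2+\sC)^{1/2}.
\]

A \emph{symbol} is a function $m=\sum_{|Q|\le1/r_0}e^{iQ\cdot x}m_Q(p)$.
Its Weyl quantization $\Op(m)$ sends $e^{ip\cdot x}$ to
$\sum_Qm_Q(p+Q/2)e^{i(p+Q)\cdot x}$. For $f\in\cA$ with angular mean
$f_{\rm av}(x)$, we put $\Op(f)=\Op(f^\sharp)$, where
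\[
f^\sharp(x,p)=f_{\rm av}(x)+\chi(|p|/k)\bigl(f(x,p/|p|)-f_{\rm av}(x)\bigr)
\]
and $\chi\in C_c^\infty(1/2,2)$ equals one near $1$. In particular $\Op(1)=I$.
We use the weights and the norm
\[
w_a=(1+|x-a|^2)^{-2},\qquad h=i+\frac{p^2-k^2}k,\qquad
\|m\|_*^2=\frac1k\sum_{|\alpha|\le10}\iint
\frac{|\partial_p^\alpha m|^2}{|h|^2}\dd x\dd p.
\]
Since $l\le10k$ on $\cA$, we have $\|f^\sharp\|_*\lesssim\|f\|$ and
\begin{equation}\label{eq:der}
\|\partial_x^\alpha\partial_p^{\alpha'}f^\sharp\|_*
\lesssim_{\alpha,\alpha'}r_0^{-|\alpha|}\|\Lambda f\|
\qquad\text{if }(\alpha,\alpha')\ne0.
\end{equation}

\section{Main results}\label{sec:main}
\subsection{The local law}
\begin{theorem}\label{thm:local}
Assume \eqref{eq:v}, and let $\Sigma_0,R_\mu$ be the solution of
\eqref{eq:dyson} with $\im\Sigma_0\ge0$. For every $\gamma$ there are a
constant $C$ and an almost surely finite $k_0$ such that the following holds
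for all $z=k^2+i\tau$ with $k\ge k_0$ and $k^{-\gamma}\le\tau\le1/k$.

\textup{\textbf{1.}}~For all $|a|,|b|\le k^\gamma$,
\[
\bigl\|\one_a\bigl((H-z)^{-1}-R_\mu(z)\bigr)\one_b\bigr\|\le Ck^{-1-1/12}.
\]

\textup{\textbf{2.}}~The self-energy satisfies
$\bigl\|\bigl(\SSS[(H-z)^{-1}]-\Sigma_0(z)\bigr)\one_{B(0,k^\gamma)}\bigr\|
\le Ck^{-1-1/12}$.
\end{theorem}

Both $\one_aR_\mu\one_a$ and $\Sigma_0$ have norm of order $1/k$.

\begin{theoremcorollary}[Delocalization beyond every power]
Almost surely, for every $\gamma$ and all sufficiently large $k$, each
normalized $\psi$ in the spectral subspace of $H$ for
$[k^2-k^{-5\gamma},k^2+k^{-5\gamma}]$ satisfies
$\|\one_{B(0,k^\gamma)}\psi\|\le k^{-\gamma}$. This applies in particular to
every eigenfunction with eigenvalue $k^2$.
\end{theoremcorollary}
\begin{proof}
Take $\tau=k^{-5\gamma}$. The spectral projection is at most
$2\tau\im(H-z)^{-1}$, so $\|\one_a\psi\|^2\lesssim\tau/k$. Sum over
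$O(k^{3\gamma})$ unit balls.
\end{proof}

\subsection{The motion of a fast wave packet}
Let $\varphi\in C_c^\infty(\R^3)$ be real, radial, and normalized in $L^2$, and
let $e\in\mathbb S^2$. Denote by $X_k(t)$ a random vector with density
$\EE|e^{-itH}(e^{ike\cdot x}\varphi)|^2$. Put
\begin{equation}\label{eq:kappa}
\kappa=\frac{\sigma^2}{32\pi^2}\int_{\R^2}|q|^2|\widehat v(q,0)|^2\dd q.
\end{equation}

\begin{theorem}\label{thm:diff}
Assume \eqref{eq:v}. The following limits hold in distribution as $k\to\infty$.

\textup{\textbf{1.}}~Let $\omega_s$ be the diffusion on $\mathbb S^2$ with
generator $\kappa\Delta_{\mathbb S^2}$ started at $e$. For every $t>0$,
\[
k^{-4}X_k(k^3t)\longrightarrow2\int_0^t\omega_s\dd s.
\]

\textup{\textbf{2.}}~Suppose that $T_k/k^3\to\infty$ and $T_k\le k^\gamma$ for
some $\gamma$. Then
\[
\frac{X_k(T_k)}{\sqrt{2\mathcal D_kT_k}}\longrightarrow\mathcal N(0,I_3),
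\qquad \mathcal D_k=\frac{2k^5}{3\kappa}.
\]
\end{theorem}

\paragraph{Scope of the theorems.}
No time average is taken in Theorem~\ref{thm:diff}. The exponent $\gamma$ is
arbitrary but is fixed before $k\to\infty$. We do not treat $\tau\downarrow0$
at a fixed energy, and we do not prove absolute continuity of the spectrum.

\subsection{The Boltzmann resolvent in finite volume}
Both theorems rest on the following statement about typical realizations.

\begin{theorem}\label{thm:torus}
Let $H$ be given by \eqref{eq:H} on $\TT$. For $\tau$ as in \eqref{eq:range},
put $G=(H-k^2-i\tau)^{-1}$ and $M=(-\Delta-k^2-i\tau-i\Gamma)^{-1}$. With
overwhelming probability:

\textup{\textbf{1.}}~$\|\one_a(G-M)\one_b\|\lesssim\eps/k$ for all $a,b\in\TT$.

\textup{\textbf{2.}}~For all $f,g\in\cA$,
\[
\bigl|\tau\ip{G\Op(g)}{\Op(f)G}-\ip g{\sK f}\bigr|\le\vartheta\|f\|\|g\|,
\qquad \sK=\tau\,(\tau+\Gamma\sC-k\,\omega\cdot\nabla_x)^{-1}.
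\]
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:local}--\ref{thm:torus}]
Section~\ref{sub:flow} defines a flow on $0\le t\le1$ and stops it at the first
time $t_*$ when one of the conditions (S0)--(S3) is saturated. With overwhelming
probability all of them are strict at $t_*$. This is shown for (S0) in
Section~\ref{sub:flow}, for (S2) and (S3) in Lemma~\ref{lem:stab}, and for (S1)
in Lemma~\ref{lem:local}. Thus $t_*=1$. Part~1 of Theorem~\ref{thm:torus} is
then \eqref{eq:blocks}, and part~2 follows from Lemma~\ref{lem:stab} and
\eqref{eq:shell1}. Section~\ref{sub:space} deduces Theorems~\ref{thm:local}
and~\ref{thm:diff}.
\end{proof}

\section{Proofs}\label{sec:proofs}
\subsection{The Brownian flow and the stopping time}\label{sub:flow}
Let $W_t$ be a cylindrical Brownian motion on $L^2(\TT)$ and
$V_t=\int v_c\dd W_t(c)$. For $0\le t\le1$ put $H=-\Delta+V_t$ and
\[
u=u_t=1-t+\tau/\Gamma,\qquad \eta=\Gamma u,\qquad N=u_0/u,\qquad
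G=(H-k^2-i\eta)^{-1}.
\]
Then $G=M$ at $t=0$, $\eta=\tau$ at $t=1$, $u\asymp k\eta\asymp1/N$, and
$\int_0^1\mathrm dt/u\lesssim\log k$. The operator $G$ equals its transpose and
satisfies the Ward identity $G^*G=GG^*=\eta^{-1}\im G$. By It\^o's formula,
\begin{equation}\label{eq:dG}
\mathrm dG=-\int Gv_cG\dd W_t(c)+GDG\dd t,\qquad
D=\SSS[G]-i\Gamma=\SSS[G-M]+D_0,
\end{equation}
where $D_0=\SSS[M]-i\Gamma$.

\paragraph{Local parts.}
Let $\cL^n$ be the space of families $Y=(Y_a)_{a\in\TT}$ of operators on
$L^2(B(a,1))$, with norm $(\int\|Y_a\|_n^n\dd a)^{1/n}$. For any family of
operators, $\|Y\|^2$ means $\int\|Y_a\|_2^2\dd a$. Put
$(\loc Z)_a=\sqrt{v_a}Z\sqrt{v_a}$, so that $\loc^*\loc=\SSS$. We constantly use
\begin{equation}\label{eq:orth}
\int\|Zw_a\|_2^2\dd a\lesssim\|Z\|_2^2,\qquad
\Bigl\|\int Z_aw_a\dd a\Bigr\|_2^2\lesssim\int\|Z_a\|_2^2\dd a.
\end{equation}
Functions on the shell are mapped into $\cL^2$ by
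\[
(\iota f)_a=\frac{k}{16\pi^2\sqrt\Gamma}\int f(a,\omega)\,
|\sqrt{v_a}e^{ik\omega\cdot x}\rangle\langle\sqrt{v_a}e^{ik\omega\cdot x}|
\dd\omega.
\]
By \eqref{eq:S0}, $\iota^*\iota=\sS_0$. Hence
$\|f\|\le\eps^{-1/8}\|\iota f\|$ on $\cA$. Let $\Pi$ be the orthogonal
projection onto $\iota\cA$.

Identify all balls $B(a,1)$ by translation. Translations of the label $a$ and
rotations of the ball then act isometrically on every $\cL^n$. Let $\fA$ be the
following average of these actions. The translation is distributed according
to a fixed even Schwartz probability density with compactly supported Fourier
transform, dilated by $k^{-\delta}r_0\sqrt N$. The rotation is uniform among
those of angle at most $\min(\pi,k^{-1-\delta}\sqrt N)$. The operator $\fA$ is
self-adjoint, and it multiplies $\iota(e^{iQ\cdot x}Y_l)\in\iota\cA$ by
$1+O(k^{-\delta}\sqrt N\Lambda)$.

\paragraph{The observables.}
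For $f,g\in\cA$ we always write
\[
A=\Op(f),\qquad \beta=\Op(g)^*=\Op(\bar g),\qquad X=[G,A],\qquad J_c=[v_c,A].
\]
We follow the blocks $F_{ab}=k\sqrt{v_a}(G-M)\sqrt{v_b}$, the operators
\[
PY=u\loc\bigl(G^*(\loc^*Y)G\bigr),\qquad P^+Y=u\loc\bigl(G(\loc^*Y)G\bigr),
\]
and the extension $\widetilde P$ of $P$ in which $\loc^*Y$ is replaced by
$\int w_cY_cw_c\dd c$, with $Y_c$ acting on $L^2(\TT)$. Thus $P$ is
$\widetilde P$ composed with a fixed bounded map. We also follow
\[
\sx f=\sqrt{u\eta}\,\loc(G^*X),\qquad
\sy f=\Gamma^{-1/2}\loc[G-M,A],\qquad
\ip g{\sW f}=\eta\tr(\beta G^*X).
\]
The operator $1-\sW$ will be compared with
\[
\sK_t=(1+\sL_t)^{-1},\qquad \sL_t=(t\sC-\sT)/u_t,
\]
in the seminorm
\[
|f|_t^2=\re\ip f{(1-\sK_t)f}+\ip f{\sC f}.
\]
This seminorm is invariant under complex conjugation and under
$\omega\mapsto-\omega$; the latter exchanges $\sK_t$ and $\sK_t^*$. These two
operations correspond to $A\mapsto A^*$ and $A\mapsto A^{\mathrm T}$. Constants
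are annihilated by $\sx$, $\sy$, $\sW$, $\sW^*$, $1-\sK_t$, and $|\cdot|_t$, so
we may assume $f,g\perp1$ when estimating these objects.

\paragraph{The stopping time.}
Let $\varrho=(|p^2-k^2|+k^{-1+4\delta})^{-1/2}$, and fix $n_0$ large in terms
of $\gamma$ and $\delta$. Let $t_*$ be the first time at which one of
\begin{align}
&\|V_t\|_{C^{n_0}}\le k^\delta,\qquad\|\varrho V_t\varrho\|\le k^{-\delta},\tag{S0}\\
&\sup\nolimits_{a,b}\|F_{ab}\|\le\eps,\tag{S1}\\
&\sup\bigl\{|\ip g{(1-\sW-\sK_t)f}|:f,g\in\cA,\ |f|_t,|g|_t\le1\bigr\}\le1,\tag{S2}\\
&\|P^*(1-\fA)\|_{\cL^2\to\cL^2}\le1/\log k\tag{S3}
\end{align}
is not strict, with $t_*=1$ if there is no such time. At $t=0$, (S2) holds by
Lemma~\ref{lem:init}. Condition (S3) is used only in Section~\ref{sub:local},
and it holds at $t=0$ by the proof of Lemma~\ref{lem:stab}.

With overwhelming probability, (S0) is strict on all of $[0,1]$. The first
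bound is a Gaussian tail estimate. The second follows from
Lemma~\ref{lem:ito}, because
$\|\varrho\,\SSS[\varrho^2]\varrho\|\lesssim k^{-4\delta}\log k$ by
\eqref{eq:free1}. Under (S0), $\|G\|_2$ is bounded by a power of $k$, and so
are the Hilbert--Schmidt norms of all our observables and of their It\^o
coefficients.

\subsection{The kinetic resolvent}
\begin{lemma}\label{lem:kin}
For $f\in\cA$ and $s\le t$,
\begin{gather}
\|(1-\sK_t)f\|+\sqrt N\|\Lambda\sK_tf\|+\|\min(1,\sqrt N\Lambda)f\|
\lesssim|f|_t\lesssim\|f\|,\label{eq:kin1}\\
|\sK_s^{-1}\sK_tf|_s\lesssim(u_t/u_s)^{1/2}|f|_t,\qquad|f|_s\lesssim|f|_t.
\label{eq:kin2}
\end{gather}
In particular $\|\Lambda f\|\lesssim|f|_t$.
\end{lemma}
\begin{proof}
Put $\phi=\sK_tf$, so that $f=\phi+\sL_t\phi$. Since $\sT$ is skew-adjoint and
$1+t/u=N$, we have $\|\sK_t\|\le1$ and
\begin{equation}\label{eq:equiv}
|f|_t^2\asymp N\ip\phi{\sC\phi}+\|\sL_t\phi\|^2.
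\end{equation}
The identity $\sT\phi=t\sC\phi-u\sL_t\phi$ gives
$N\|\sT\phi\|^2\lesssim|f|_t^2$. Fix a frequency $Q$, and consider the band
$|\omega\cdot Q|\le c_1|Q|/k$ with $c_1$ small. Outside it,
$|\sT|\gtrsim k|Q|$. From any point inside it, $\sS_0$ jumps out with
probability $\gtrsim1$. As $\sC\ge1-\sS_0$, the mass of $\phi_Q$ inside is at
most a constant times its mass outside plus $\ip{\phi_Q}{\sC\phi_Q}$. Therefore
\[
\min(1,k|Q|)^2\|\phi_Q\|^2\lesssim\|\sT\phi_Q\|^2+\ip{\phi_Q}{\sC\phi_Q}.
\]
This bounds $\sqrt N\|\Lambda\phi\|$, and \eqref{eq:kin1} follows.

With $\theta=u_t/u_s$ we have $\sL_s=\theta\sL_t-(1-\theta)\sC$. Applying
\eqref{eq:equiv} at time $s$ gives the first bound in \eqref{eq:kin2}. The
second follows from $f-\sK_s^{-1}\phi=\sL_t\phi-\sL_s\phi$. We also note that
$\sK_s^{-1}\sK_t=\theta+(1-\theta)\sS\sK_t$ preserves $\cA$.
\end{proof}

\subsection{Estimates before the stopping time}\label{sub:apriori}
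This section is deterministic, and $t\le t_*$. Every norm bound below remains
true if $G$ or $D$ is replaced by its adjoint or the order of the factors is
reversed. The proofs are the same, and we use these variants without comment.
Put $B_a=B(a,k^{11/10})$; the radius may be changed by a constant factor.

\begin{lemma}[Resolvent bounds]\label{lem:res}
For $j,j'\in\{0,1\}$ and all $a,b$,
\begin{gather}
\|w_ah^j(G-M)h^{j'}w_b\|\lesssim\frac\eps k,\quad
\|w_aGh^jw_b\|\lesssim\frac1k,\quad
\|Gh^jw_b\|\lesssim\frac1{\sqrt u},\quad\|DG\|\lesssim\frac\eps u,\label{eq:blocks}\\
\eta^2\|\one_{B_a}G\|^2+u\|\one_{B_a}Gw_b\|^2\prec k^{-9/10},\label{eq:near}\\
\|\one_bGh^jw_a\|^2\lesssim k^{-2}\bigl(\eps^2+\one_{B_a}(b)\bigr),\qquad
\|G\,\SSS[Gw_a^2G^*]G^*\|\lesssim\eps^2u^{-2}.\label{eq:far}
\end{gather}
Moreover, let $\mathfrak m(\Omega)=\|\one_\Omega(p)G\one_b\|_2^2$ and
$s_N=\min(N,k)$. Then, for every $p_0$,
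\begin{equation}\label{eq:mom}
\mathfrak m\{||p|-k|>1\}\prec N,\qquad
\mathfrak m\{|p-p_0|\le s_N\}\prec s_N^2N.
\end{equation}
\end{lemma}
\begin{proof}
Without the factors $h$, the first three bounds in \eqref{eq:blocks} follow
from (S1), \eqref{eq:free1}, and the Ward identity. To insert $h$, use
$hG=iG+k^{-1}(1+(i\eta-V_t)G)$ and its analogue for $M$. By \eqref{eq:free2},
\begin{equation}\label{eq:D0}
\|D_0G\psi\|\prec k^{-2}(\|\psi\|+\|G\psi\|),
\end{equation}
which gives the last bound.

Let $G'$ be the resolvent of $H$ at $k^2+i\eta'$, where
$k^{-1+4\delta}\le\eta'\le1$. By (S0), its Born series converges geometrically,
and $G'=\varrho\,O(1)\varrho$. Hence, by \eqref{eq:free1} and the Ward identity,
\begin{equation}\label{eq:Gprime}
\|\one_{B(a,r)}G'w_b\|^2\prec r/k^2,\qquad
\|\one_{B(a,r)}G'\|^2\prec r/(k\eta'),\qquad 1\le r\le k^2.
\end{equation}
Take $\eta'=k^{-1+4\delta}$ and $\zeta=i(\eta-\eta')$. The identity
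$G=G'+\zeta G'G$ gives \eqref{eq:near}. The first bound in \eqref{eq:far}
follows from \eqref{eq:blocks} and $|M(x,y)|\lesssim1/|x-y|$. Together with
\eqref{eq:near}, it implies the second.

Let $\chi(p)$ be a cutoff with bounded derivatives. By Lemma~\ref{lem:fact}
and \eqref{eq:blocks},
\[
\|G\chi(p)\one_b\|_2^2\lesssim N\int_{\operatorname{supp}\chi}|h|^{-2}\dd p.
\]
In particular, $\mathfrak m$ has total mass $O(k^2N)$. The first bound in
\eqref{eq:mom} follows from this and $G=(p^2-k^2-i\eta)^{-1}(1-V_tG)$. For the
second, truncate $G=\sum_n\zeta^nG'^{\,n+1}$ after $Nk^{5\delta}$ terms, the Born
series after $k^\delta$ terms, and $V_t$ at frequency $k^\delta$. The error is
an arbitrarily large negative power of $k$ if $n_0$ is large, and the truncated
operator changes momenta by $\prec N$. We may thus insert a cutoff $\chi$ to a
ball of radius $\prec N$, for which the last integral is $\prec s_N^2$.
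\end{proof}

The bounds \eqref{eq:mom} will enter through the elementary inequality
\begin{equation}\label{eq:volume}
\frac{s_N^2(N+k^2)}{(r_0\sqrt N)^3}\lesssim k^{-1/5}\qquad(N\ge1),
\end{equation}
whose worst case is $N=k$.

For an operator $Z$ put $\nG Z=\sqrt\eta\,(\|GZ\|_2+\|ZG\|_2)$. By
\eqref{eq:orth} and \eqref{eq:blocks},
\begin{equation}\label{eq:localG}
\Bigl[\!\!\Bigl[\int w_cY_cw_c\dd c\Bigr]\!\!\Bigr]\lesssim k^{-1/2}\|Y\|.
\end{equation}
Define $I_A=\int J_c(\im G)v_c\dd c$ and $I_A'=\int v_c(\im G)J_c\dd c$.

\begin{lemma}[Restriction to the shell]\label{lem:shell}
For every symbol $m$ and all $f,g\in\cA$,
\begin{gather}
\eta\|G\Op(m)\|_2^2=\|m(x,k\omega)\|^2+O(\eps)\|m\|_*^2,\label{eq:shell1}\\
\nG{\Gamma^{-1/2}\loc^*\iota f-\Op(\sS f)}\lesssim\eps^{1/2}\|f\|,\label{eq:shell2}\\
\nG{\Gamma^{-1}I_A+\Op(\sC f)}+\nG{\Gamma^{-1}I_A'-\Op(\sC f)}
\lesssim\eps^{1/2}\|\Lambda f\|,\label{eq:shell3}\\
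-\frac1{2\Gamma}\int\tr\bigl([v_c,\beta](\im G)J_c\im G\bigr)\dd c
=\ip g{\sC f}+O(\eps)\|\Lambda f\|\|\Lambda g\|,\label{eq:shell4}\\
\eta\|G[A,\beta]G\|_1\lesssim r_0^{-1}\|\Lambda f\|\|\Lambda g\|.\label{eq:shell5}
\end{gather}
\end{lemma}
\begin{proof}
In \eqref{eq:shell1}, \eqref{eq:shell3}, and \eqref{eq:shell4}, we may replace
$\im G$ by $\im M$ with relative error $O(\eps)$, by Lemma~\ref{lem:fact} and
\eqref{eq:blocks}. What remains are explicit momentum sums, which we evaluate
by \eqref{eq:free3}. Suprema over unit cubes are controlled by Sobolev's
inequality, and dropping a shift by $Q$ costs a relative error $O(1/r_0)$.

The left side of \eqref{eq:shell1} becomes
$\sum_{Q,p}|m_Q(p-Q/2)|^2\im M(p)$, which proves it. The operator
$\Gamma^{-1/2}\loc^*\iota f$ has the symbol
\[
m_Q(p)=\frac k{16\pi^2\Gamma}\int f_Q(\omega)\,
\widehat v(p+Q/2-k\omega)\,\widehat v(p-Q/2-k\omega)\dd\omega.
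\]
Here $\|m\|_*\lesssim\|f\|$, and $m=\sS f+O(\|f\|/r_0)$ on the shell. So
\eqref{eq:shell1} gives \eqref{eq:shell2}. Likewise $\Gamma^{-1}I_A$ becomes the
operator with symbol
\[
\Gamma^{-1}L^{-3}\sum_{p'}|\widehat v(p'-p+Q/2)|^2\im M(p')
\bigl(f_Q^\sharp(p'+Q/2)-f_Q^\sharp(p)\bigr).
\]
By \eqref{eq:der} its $*$-norm is $O(\|\Lambda f\|)$, and on the shell it equals
$-\sC f+O(\|\Lambda f\|/r_0)$. Since $I_A'=-(I_{A^*})^*$, this proves
\eqref{eq:shell3}. In \eqref{eq:shell4}, restricting both momenta to the shell
gives the Dirichlet form of $\sS_0$, which is $\ip g{\sC f}$.

The amplitudes of $A\beta$ and $\beta A$ are
$f^\sharp_Q(p\pm Q'/2)\,\bar g^\sharp_{Q'}(p\mp Q/2)$. Taylor expansion of the
first around the second writes $[A,\beta]$ as a finite combination of
\[
\Op(\partial_x^\alpha\partial_p^{\alpha'}\bar g^\sharp)\,
\Op(\partial_p^\alpha\partial_x^{\alpha'}f^\sharp),\qquad(\alpha,\alpha')\ne0,
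\]
and a remainder supported in $|p|\le3k$. For an expansion of order $n$, the
remainder has trace norm $O_n(L^Cr_0^{-n})\|\Lambda f\|\|\Lambda g\|$, with $C$
absolute. Take $n$ large, and apply \eqref{eq:shell1} and \eqref{eq:der} to each
factor of the other terms. This proves \eqref{eq:shell5}.
\end{proof}

\begin{lemma}[Commutator bounds]\label{lem:comm}
For $f\in\cA$ with $f\perp1$,
\begin{gather}
\sqrt\eta\|X\|_2\lesssim|f|_t,\qquad
\sqrt\eta\|XD\|_2+\nG{[D,A]-\sqrt\Gamma\loc^*\sy f}\lesssim\frac\eps k|f|_t,
\label{eq:X1}\\
\eta\int\|\one_{B_a}X\sqrt{v_a}\|_2^2\dd a\prec k^{-1/10}|f|_t^2,\label{eq:X2}\\
\sup\nolimits_c\,k\|AGw_c\|_2^2\lesssim\eps^2|f|_t^2.\label{eq:X3}
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{eq:shell5},
$\eta\|X\|_2^2=2\re\ip f{\sW f}+O(r_0^{-1})\|\Lambda f\|^2$. So (S2) gives the
first bound. Lemma~\ref{lem:fact}, applied to $[A,V_t]$ and to the symbol of
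$[A,p^2]h^{-1}$, gives
\begin{equation}\label{eq:AH}
\sqrt\eta\,\|G[A,H]h^{-1}\|_2\prec(k/r_0)\|\Lambda f\|.
\end{equation}
Since $X(p^2-k^2)=G[A,H]+X(i\eta-V_t)$, \eqref{eq:free2} yields
$\sqrt\eta\|XD_0\|_2\prec k^{-19/10}|f|_t$. This bounds $XD$. Next,
\[
[D,A]-\sqrt\Gamma\loc^*\sy f=[D_0,A]+\int\bigl(J_c(G-M)v_c+v_c(G-M)J_c\bigr)\dd c.
\]
The symbol of $[D_0,A]$ has $*$-norm $O(\|\Lambda f\|/(kr_0))$. The integral is
estimated by Lemma~\ref{lem:fact}, \eqref{eq:blocks}, and \eqref{eq:localG}.
This proves \eqref{eq:X1}.

Now take $\eta'=k^{-1/5}$. By \eqref{eq:Gprime}, the bound \eqref{eq:AH} also
holds for $G',\eta'$, and $\|hG'\|\prec1/\eta'$. Thus $X'=G'[A,H]G'$ satisfies
$\eta\|X'\|_2^2\prec k^{-1/5}|f|_t^2$. Moreover,
\[
X=X'+\zeta G'X+\zeta XG'-\zeta^2G'XG',\qquad\zeta=i(\eta-\eta').
\]
The integral in \eqref{eq:X2} is the squared Hilbert--Schmidt norm of the
kernel within distance $\asymp k^{11/10}$ of the diagonal. In each of the last
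three terms, this restriction gains the factor
$|\zeta|^2\sup_a\|\one_{B_a}G'\|^2\prec k^{-1/10}$. This proves \eqref{eq:X2}.

For \eqref{eq:X3} we may replace $w_c$ by $\one_c$. Split $f$ according to
$N\Lambda^2>1$ or $N\Lambda^2\le1$. The first part has $\|f\|\lesssim|f|_t$ by
\eqref{eq:kin1}. For it, $k\|A(G-M)\one_c\|_2^2\lesssim\eps^2\|f\|^2$ by
Lemma~\ref{lem:fact} and \eqref{eq:blocks}. The triangle and Cauchy--Schwarz
inequalities in $Q$ give $k\|AM\one_c\|_2^2\lesssim k^2r_0^{-3}\|f\|^2$.

The second part has $|Q|\le1/r$, where $r=r_0\sqrt N$, and
$l\lesssim k/\sqrt N$. Cover $\mathbb S^2$ by caps of radius $s_N/k$. By the
local Sobolev inequality, the suprema of $|f_Q|^2$ over the caps have sum
$\lesssim(1+k^2/N)\int|f_Q|^2\dd\omega$. Hence \eqref{eq:mom} gives
\[
\|AG\one_c\|_2\le\sum_Q\Bigl(\int|f_Q^\sharp(p+Q/2)|^2\dd\mathfrak m\Bigr)^{1/2}
\prec s_N(N+k^2)^{1/2}\sum_Q\Bigl(\int|f_Q|^2\dd\omega\Bigr)^{1/2}.
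\]
We have $N\Lambda^2\ge r^2|Q|^2$, and $N\Lambda^2\gtrsim k^{-2}$ when $Q=0$.
Since $k^2+\sum_{0<|Q|\le1/r}(r|Q|)^{-2}\lesssim(L/r)^3$, the square of the last
sum is $\lesssim k^{-1}r^{-3}N\|\Lambda f\|^2$. Now use \eqref{eq:volume} and
\eqref{eq:kin1}.
\end{proof}

\subsection{The martingale terms}\label{sub:mart}
\begin{lemma}\label{lem:mart}
With overwhelming probability, for all $t\le t_*$, the martingale parts of
$\widetilde P$, $P^+$, $\sx$, $\sy$, and $\sW$ have norm $\prec k^{-1/20}$.
Here the arguments $f,g$ are measured in $|\cdot|_t$.
\end{lemma}
\begin{proof}
It suffices to consider $t$ in a grid of polynomially small mesh. By
\eqref{eq:kin2}, we may then use the fixed norm $|\cdot|_t$ on all of $[0,t]$.
By Lemma~\ref{lem:ito}, we must bound the two square functions of each noise
coefficient by $\prec k^{-1/10}/u$. The coefficients are the derivatives
$\partial_c$ in the direction $v_c$. We use both forms of
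\begin{equation}\label{eq:dX}
-\partial_cX=Xv_cG+GJ_cG+Gv_cX=Gv_cGA-AGv_cG.
\end{equation}
Normalize $\|Y\|=|f|_t=|g|_t=1$. Let $Z$ be $\loc^*Y$ or $\int w_cY_cw_c\dd c$.
By \eqref{eq:localG}, $\|GZ\|_2+\|ZG\|_2\lesssim u^{-1/2}$.

\paragraph{1. The operators $\widetilde P$ and $P^+$.}
Their coefficients, and the adjoints of these, lead to variants of
\[
u^2\iint\|w_aGZGv_cGw_a\|_2^2\dd c\dd a
\lesssim u^2\sup_a\|G\,\SSS[Gw_a^2G^*]G^*\|\,\|GZ\|_2^2\lesssim\eps^2/u.
\]

\paragraph{2. The first square functions of $\sx$ and $\sy$.}
Use the first form of \eqref{eq:dX} and the Ward identity. Then
$\int\|\partial_c\sy f\|^2\dd c$ and $\int\|\partial_c\sx f\|^2\dd c$ are bounded
by $\iint\|\sqrt{v_a}\,\Phi_c\sqrt{v_a}\|_2^2\dd a\dd c$, summed over variants of
\[
\Phi_c=\sqrt k\,Xv_cG,\qquad\sqrt k\,GJ_cG,\qquad
\sqrt{u\eta}\,G^*Xv_cG,\qquad\sqrt{u\eta}\,G^*v_cG^*X.
\]
In the first three cases, apply the first bound of \eqref{eq:far} to the last
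factor $G$; in the second case write $J_c=w_cY_cw_ch$ beforehand. The term
$\eps^2$ contributes $O(\eps^2/u)$. The term with $c\in B_a$ contributes
$\prec k^{-1/10}/u$, by \eqref{eq:X2} in the first case and by \eqref{eq:near} in
the other two. The fourth case is $O(\eps^2/u)$ by the second bound of
\eqref{eq:far}.

\paragraph{3. The second square functions of $\sx$ and $\sy$.}
We must bound $\int\sup_f|\ip Y{\partial_c\sy f}|^2\dd c$ and its analogue for
$\sx$. Use the second form of \eqref{eq:dX}, and split $v_c$ into two square
roots. By \eqref{eq:X3},
\[
\sqrt k\,|\tr(Z^*Gv_cGA)|\le\sqrt k\,\|Z^*G\sqrt{v_c}\|_2\|\sqrt{v_c}GA\|_2
\lesssim\eps\|Z^*G\sqrt{v_c}\|_2,
\]
and the square has integral $O(\eps^2/u)$. The other term for $\sy$ is the same.
For $\sx$ we have the traces of $\sqrt{u\eta}\,Z^*$ against
\[
G^*v_cG^*GA,\qquad G^*v_cG^*AG,\qquad G^*Gv_cGA,\qquad G^*AGv_cG.
\]
In each, $A$ is joined to $v_c$ by $G$, $G^*$, or $\eta^{-1}\im G$. The third
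resolvent costs $1/\eta$, and $\sqrt{u\eta}/\eta\asymp\sqrt k$. The same bound
follows.

\paragraph{4. The form $\sW$.}
By the first form of \eqref{eq:dX},
\[
-\ip g{\partial_c\sW f}
=\eta\tr\beta\bigl(G^*v_cG^*X+G^*Xv_cG+G^*GJ_cG+G^*Gv_cX\bigr).
\]
Apply \eqref{eq:X3} to $\beta$. Uniformly in $g$, the modulus is at most a
constant times
\[
\eps k^{-1/2}\bigl(\eta\|\sqrt{v_c}G^*X\|_2+\eta\|G^*X\sqrt{v_c}\|_2
+u^{-1/2}\|Y_c\|_2+\|\sqrt{v_c}X\|_2\bigr),
\]
where again $J_c=w_cY_cw_ch$. The square has integral $O(\eps^2/u)$. For the
other square function, exchange the roles of $f$ and $g$ by means of
$\ip g{\sW f}=\eta\tr([\beta,G]G^*A)$.
\end{proof}

\subsection{The Boltzmann equation}\label{sub:boltz}
In this section $t\le t_*$, and we work on the event of Lemma~\ref{lem:mart}.
A dot denotes $u$ times the It\^o drift, that is, the drift in the time
$\log N$. This time ranges over an interval of length $O(\log k)$.

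\begin{lemma}[Reduction to the shell]\label{lem:red}
We have $\|P^+\|+\|(1-\Pi)\widetilde P\|+\|P(1-\Pi)\|\le\vartheta$ and
$\|\sy f\|+\|(1-\Pi)\sx f\|\le\vartheta|f|_t$.
\end{lemma}
\begin{proof}
By \eqref{eq:dG} and $\|DG\|\lesssim\eps/u$,
\[
\dot{\widetilde P}=P\widetilde P-\widetilde P+O(\eps),\qquad
\dot P^+=(P^+)^2-P^++O(\eps).
\]
The initial values are estimated in Lemma~\ref{lem:init}. In each equation we
subtract the martingale part, which changes the right side by $O(\vartheta)$.
The bound on $P^+$ is then immediate.

Let $d=\|(1-\Pi)P\|$. Transposition commutes with $\Pi$ and conjugates $P$ to
$P^*$, so also $\|P(1-\Pi)\|=d$. By \eqref{eq:shell1} and \eqref{eq:shell2},
\begin{equation}\label{eq:PW}
\ip{\iota g}{P\iota f}=\eta\ip{G\Op(\sS g)}{\Op(\sS f)G}
+O(\eps^{1/4})\|\iota f\|\|\iota g\|,
\end{equation}
and hence $\|\Pi P\Pi\|\le1+\vartheta$. Thus $\|P\|\le1+2d+\vartheta$. The drift
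of $(1-\Pi)P$ is $(1-\Pi)P(P-1)+O(\eps)$, so its norm grows at a rate at most
$2d^2+\vartheta$. It follows that $d\le\vartheta$. The equation for
$\widetilde P$ now gives the bound on $(1-\Pi)\widetilde P$.

The drift of $X$ is $XDG+GDX+G[D,A]G$. By \eqref{eq:X1},
\[
\dot\sy f=P^+\sy f+O(\eps|f|_t).
\]
Since $\sy=0$ at $t=0$, this bounds $\sy$. The cross variation of $G^*$ and $X$ is
\[
G^*\SSS[G^*X]G+\eta^{-1}G^*I_A'G+G^*(u^{-1}+\eta^{-1}\im D)X.
\]
The term $u^{-1}$ cancels the derivative of $\sqrt{u\eta}$. By
Lemma~\ref{lem:fact}, $\Gamma^{-1/2}I_A'=\int w_cY_cw_c\dd c$ with
$\|Y\|\lesssim|f|_t$. Therefore
\[
\dot\sx f=P\sx f+\widetilde PY+O(\eps|f|_t+\|\sy f\|).
\]
Apply $1-\Pi$, use $\|\sx f\|\lesssim|f|_t$, and integrate.
\end{proof}

For forms on $\cA$, we write $\approx$ for equality up to
$O(\vartheta|f|_t|g|_t)$.

\begin{lemma}[The Riccati equation]\label{lem:ric}
We have $\dot\sW\approx\sW-\sW\sS\sW-\sW\sC-\sC\sW+\sC$.
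\end{lemma}
\begin{proof}
We first derive an identity, and then evaluate its terms.

\paragraph{1. An exact formula for the drift.}
The Cayley transform $U=1+2i\eta G$ is unitary, and $U^*G=G^*$. By
\eqref{eq:dG}, $U^*\mathrm dU=i\,\mathrm d\Theta-\frac12(\mathrm d\Theta)^2$, where
\[
\mathrm d\Theta=-2\eta\int G^*v_cG\dd W_t(c)
+\bigl(2\eta G^*(\re D)G-2\Gamma\re G\bigr)\dd t
\]
is self-adjoint. Put $\widehat X=U^*X=[G^*,A]U$ and
$A'=U^*AU=A-2i\eta\widehat X$. Then
\[
\mathrm d\tr(\beta A')=i\tr\bigl([\mathrm d\Theta,\beta]A'\bigr)
+\tfrac12\tr\bigl([\mathrm d\Theta,\beta][\mathrm d\Theta,A']\bigr),
\]
and $[G^*v_cG,A']=U^*[Gv_cG^*,A]U=\widehat Xv_cG+G^*J_cG+G^*v_c\widehat X$.
On the other hand,
$\tr\beta(A'-A)=-2i\eta\tr(G[A,\beta])-4\eta\ip g{\sW f}$. Combining these
formulas, we obtain
\begin{equation}\label{eq:drift}
\begin{aligned}
\ip g{\dot\sW f}={}&\ip g{\sW f}
+\tfrac12\tr\Bigl(\bigl(iuG^*(\re D)G-iuGDG-\im G\bigr)[A,\beta]\Bigr)\\
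&-u\eta\tr\bigl([G^*(\re D)G,\beta]\widehat X\bigr)
+\tfrac\eta2\tr\bigl([G+G^*,\beta]\widehat X\bigr)\\
&-\tfrac{u\eta}2\int\tr\Bigl([G^*v_cG,\beta]
\bigl(\widehat Xv_cG+G^*J_cG+G^*v_c\widehat X\bigr)\Bigr)\dd c.
\end{aligned}
\end{equation}
The derivation is algebraic and is valid for matrices. Every term of
\eqref{eq:drift} contains at least two Hilbert--Schmidt factors $G$ or $G^*$.
The identity therefore extends to our operators by Galerkin approximation.

\paragraph{2. The small terms.}
The trace containing $[A,\beta]$ is $\approx0$ by \eqref{eq:shell5} and
$\|D\|\lesssim1/k$. The next trace is $\approx0$ by the Leibniz rule,
\eqref{eq:blocks}, \eqref{eq:X1}, and the bound on $\sy\bar g$. The Leibniz rule
splits the integral into nine terms. Two of them are
\[
-\tfrac{u\eta}2\tr\bigl([G^*,\beta]\,\SSS[GG^*]\widehat X
+\SSS[GG^*][G,\beta]\widehat X\bigr),\qquad
u\,\SSS[GG^*]=1+\Gamma^{-1}\im D.
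\]
By \eqref{eq:X1}, they cancel $\frac\eta2\tr([G+G^*,\beta]\widehat X)$ up to
$\approx0$.

\paragraph{3. The main terms.}
Put
\[
Z_1=G\widehat X=G^*[G,A],\quad Z_2=\widehat XG^*=[G^*,A]G,\quad
Z_3=G[G^*,\beta],\quad Z_4=[G,\beta]G^*.
\]
The remaining seven terms are the left side of \eqref{eq:shell4}, which gives
$\sC$, and
\begin{equation}\label{eq:six}
-\tfrac{u\eta}2\tr\bigl(Z_3\SSS[Z_1]+Z_4\SSS[Z_2]\bigr)
-\tfrac u2\tr\bigl(Z_3I_A'+Z_4I_A+I_\beta'Z_1+I_\beta Z_2\bigr).
\end{equation}
For $\phi\in\cA$, the definition of $\sW$ and \eqref{eq:shell5} give
\[
\begin{aligned}
\eta\tr(\Op(\phi)^*Z_1)&=\ip\phi{\sW f},&
\eta\tr(\Op(\phi)^*Z_2)&\approx-\ip\phi{\sW f},\\
\eta\tr(Z_3\Op(\phi))&\approx\ip g{\sW\phi},&
\eta\tr(Z_4\Op(\phi))&=-\ip g{\sW\phi}.
\end{aligned}
\]
By \eqref{eq:shell3}, the second part of \eqref{eq:six} is therefore
$\approx-\sW\sC-\sC\sW$.

Each $\sqrt{u\eta}\loc Z_j$ is obtained from a value of $\sx$ by adjoints and
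transposition, which commute with $\Pi$. By Lemma~\ref{lem:red}, it lies in
$\iota\cA$ up to an error $\vartheta|f|_t$ or $\vartheta|g|_t$. Its pairings with
$\iota\phi$ are given by \eqref{eq:shell2} and the last display. With the same
errors, $\sqrt{u\eta}\loc$ thus maps $Z_1,Z_2,Z_3^*,Z_4^*$ to
\[
\iota\sW f,\qquad-\iota\sW f,\qquad\iota\sW^*g,\qquad-\iota\sW^*g.
\]
Since $\SSS=\loc^*\loc$ and $\iota^*\iota=\sS$ on $\cA$, the first part of
\eqref{eq:six} is $\approx-\sW\sS\sW$.
\end{proof}

\begin{lemma}[Stability]\label{lem:stab}
We have $1-\sW\approx\sK_t$ and $\|P^*(1-\fA)\|\lesssim k^{-\delta}$.
\end{lemma}
\begin{proof}
The kinetic resolvent satisfies $\dot\sK=\sK\sS\sK-\sK$. By
Lemma~\ref{lem:ric}, $1-\sW$ satisfies the same equation approximately. Hence
the form $\sE=1-\sW-\sK_t$ on $\cA$ obeys
\[
\dot\sE\approx-\sE+\sK\sS\sE+\sE\sS\sK+\sE\sS\sE.
\]
Let $d_t$ be its norm with respect to $|\cdot|_t$. By \eqref{eq:kin1}, the last
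term has norm $O(d_t^2)$, and $\sS\sK$, $\sS\sK^*$ are bounded in $|\cdot|_t$. We
may therefore subtract the martingale part at the cost of $O(\vartheta)$. The
propagator of the linear part is
\[
\sE\longmapsto(u_s/u_t)\,\sK_t\sK_s^{-1}\,\sE\,\sK_s^{-1}\sK_t.
\]
By \eqref{eq:kin2}, it is uniformly bounded from the form norm at time $s$ to
the form norm at time $t$. Duhamel's formula and Lemma~\ref{lem:init} give
$d_t\lesssim(\vartheta+\sup_{s\le t}d_s^2)\log k$. By continuity,
$d_t\le\vartheta$.

Lemma~\ref{lem:red}, \eqref{eq:PW}, and \eqref{eq:shell1} now give
$P=\iota\sK_t\iota^*+O(\vartheta)$, with $\iota$ restricted to $\cA$. Hence
$\|(1-\fA)P\|\lesssim k^{-\delta}\sqrt N\|\Lambda\sK_t|_{\cA}\|+\vartheta$, and
\eqref{eq:kin1} completes the proof.
\end{proof}

\subsection{The local law}\label{sub:local}
\begin{lemma}\label{lem:local}
With overwhelming probability, $\sup_{a,b}\|F_{ab}\|\le\eps/2$ at time $t_*$.
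\end{lemma}
\begin{proof}
Fix a large integer $n$, put $\ell=k^2/u$, and define
\[
\alpha_1=\iint\|F_{ab}\|_{2n}^{2n}\dd a\dd b,\qquad
\alpha_2=\int\|F_{aa}\|_{2n-2}^{2n-2}\dd a.
\]
Let $\cR$ denote any quantity bounded by $C_nk^{C_\gamma-0.19n}$, with $C_\gamma$
independent of $n$. We estimate the drifts for $t\le t_*$ by \eqref{eq:ito} and
the inequalities of H\"older and Young. The volume and all Hilbert--Schmidt
norms are polynomial in $k$. Hence a drift of operator norm
$\prec k^{-1/10}/u$, or a square function of norm $\prec k^{-1/5}/u$,
contributes only $\cR$ to $\dot\alpha_j$.

\paragraph{Step 1. The coefficients.}
Put $F^{\rm d}=(F_{cc})_c$ and $Y^b=(F_{cb}F_{cb}^*)_c$. By \eqref{eq:dG} and
\eqref{eq:D0}, the drift of $F_{ab}$ is
$\sqrt{v_a}G(\loc^*F^{\rm d})G\sqrt{v_b}$, up to a term of norm
$\prec k^{-1}/u$. One square function of $F_{ab}$ is
\[
k^2\sqrt{v_a}G\,\SSS[Gv_bG^*]G^*\sqrt{v_a}
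\le2u^{-1}(P^*Y^b)_a+2k^2\sqrt{v_a}G\,\SSS[Mv_bM^*]G^*\sqrt{v_a}.
\]
Since $k^2\SSS[Mv_bM^*]\lesssim\one_{B_b}+k^{-1/5}$, the last term has norm
$\prec k^{-1/5}/u$ by \eqref{eq:near}. The other square function is the transpose
of this one with $a$ and $b$ exchanged, because $F_{ab}^{\mathrm T}=F_{ba}$.

\paragraph{Step 2. The averaged part of the square function.}
We claim that
\begin{equation}\label{eq:slow}
\|P^*\fA Y^b\|_{\cL^\infty}\lesssim\|\loc^*\fA Y^b\|\prec k^{-1/5}.
\end{equation}
The first inequality follows from \eqref{eq:blocks}. For the second, positivity
allows us to replace $Y^b$ by $k^2\loc(Gv_bG^*)$ and by its analogue with $M$,
which also satisfies \eqref{eq:mom}. After the average over translations, only
$\prec(L/(r_0\sqrt N))^3$ momentum transfers occur. By positivity and
Cauchy--Schwarz, each matrix element in the plane-wave basis is at most
\[
CL^{-3}k^2\sup_p\EE_O\int|\widehat v(p'-Op)|^2\dd\mathfrak m(p'),
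\]
where $O$ is the random rotation in $\fA$. For $||p'|-k|\le1$, the averaged
integrand is $\prec1/\min(N,k^2)$, and it is negligible outside a ball of radius
$\prec s_N$. By \eqref{eq:mom}, the display is $\prec L^{-3}s_N^2(N+k^2)$.
Summing over the transfers and using \eqref{eq:volume} proves \eqref{eq:slow}.

\paragraph{Step 3. The moment $\alpha_1$.}
The operator $P^*(1-\fA)$ is bounded on $\cL^\infty$. By (S3) and complex
interpolation, its norm on $\cL^n$ tends to zero as $k\to\infty$. Since
$\int\|Y^b\|_{\cL^n}^n\dd b=\alpha_1$, the square functions contribute
$o(1)\alpha_1+\cR$.

The map $Y\mapsto(u\sqrt{v_a}G(\loc^*Y)G\sqrt{v_b})_{a,b}$ has norm $O(1)$ for
the exponent $\infty$ and $O(\ell^{1/2})$ for the exponent $2$. For the exponent
$2n$, its norm is therefore $O(\ell^{1/2n})$. By (S1),
$\|F^{\rm d}\|_{\cL^{2n}}^{2n}\le\eps^2\alpha_2$. We conclude that
\begin{equation}\label{eq:alpha1}
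\dot\alpha_1\le\alpha_1+C_n\eps^2\ell\,\alpha_2+\cR.
\end{equation}

\paragraph{Step 4. The moment $\alpha_2$.}
The main part of the drift of $F^{\rm d}$ is $u^{-1}P^+F^{\rm d}$. The operator
$P^+$ is bounded on $\cL^\infty$. For this proof, we also stop the flow if
$\|P^+\|$ reaches $1/\log k$; by Lemma~\ref{lem:red}, this does not change $t_*$
with overwhelming probability. By interpolation, the drift then contributes
$o(1)\alpha_2$.

Put $G_{ac}=k\sqrt{v_a}G\sqrt{v_c}$, so that
\[
(P^*Y^a)_a=\ell^{-1}\int G_{ac}Y^a_cG_{ac}^*\dd c,\qquad
\ell^{-1}\int G_{ac}G_{ac}^*\dd c\lesssim1.
\]
The part with $c\in B_a$ has norm $\prec k^{-9/10}$ by \eqref{eq:near}. Call the
remaining part $Z_a$. Jensen's inequality in an eigenbasis of $Z_a$ gives
\[
\tr Z_a^{n-1}\le\frac{C_n}\ell\int_{c\notin B_a}
\tr\bigl(G_{ac}(Y_c^a)^{n-1}G_{ac}^*\bigr)\dd c
\le\frac{C_n}\ell\int_{c\notin B_a}\|F_{ca}\|_{2n}^{2n-2}\|G_{ac}\|_{2n}^2\dd c.
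\]
For $c\notin B_a$ we have $\|G_{ac}\|_{2n}\le\|F_{ac}\|_{2n}+O(k^{-1/10})$.
Therefore
\begin{equation}\label{eq:alpha2}
\dot\alpha_2\le\alpha_2+C_n\alpha_1/\ell+\cR.
\end{equation}

\paragraph{Step 5. Conclusion.}
Let $\alpha=\alpha_2+C_n\alpha_1/\ell$. Since $1/\ell$ decreases and
$\eps\to0$, \eqref{eq:alpha1} and \eqref{eq:alpha2} give
$\dot\alpha\le3\alpha+\cR$ for large $k$. The growth factor $N^3$ does not depend
on $n$, and $\alpha=0$ at $t=0$. Hence $\EE\alpha_1(t_*)\le\cR$.

Inserting $I=\int v_{a'}\dd a'/\int v$ on both sides of $G-M$ shows that
$\sup\|F_{ab}\|^{2n}\le C_n\alpha_1$. By Markov's inequality, the exceptional
probability is at most $C_nk^{C_\gamma-(0.19-1/6)n}$. Since $n$ is arbitrary, the
lemma follows.
\end{proof}

\subsection{Passage to the whole space}\label{sub:space}
Couple the white noises on $\TT$ and $\R^3$ so that the potentials agree for
$|x|\le L/4$. Let $\chi_L$ be a smooth cutoff at scale $L$, supported in this
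ball and equal to one for $|x|\le L/8$.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Under (S0), the geometric resolvent identity gives
\[
\|(H-z)^{-1}\chi_L-\chi_LG\|\le\tau^{-1}\|[\Delta,\chi_L]G\|
\lesssim k/(L\tau^2)\le k^{-9}.
\]
The same holds for the free operators. So part~1 of Theorem~\ref{thm:torus} is
valid on $\R^3$ for $|a|,|b|\le2k^\gamma$. Both resolvents are Lipschitz in $z$
with polynomial constants. A union bound over a grid and the Borel--Cantelli
lemma make the estimate simultaneous in all large $k$ and all $\tau$.

It remains to compare $M$ with $R_\mu$. By \cite[Section~4.4, proof of
Lemma~4.4.1]{Ka}, for large $k$ and $0<\tau\le1$, the multiplier $\mu$ of
$\Sigma_0(z)$ differs from that of $\SSS[(-\Delta-k^2-i0)^{-1}]$ by $O(k^{-2})$,
uniformly in momentum. The latter multiplier is \eqref{eq:mu0} with $k'=k$. Hence
$|\mu-i\Gamma|\lesssim k^{-2}(1+|p^2-k^2|)$. The resolvent identity gives
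$|R_\mu(p)-M(p)|\lesssim k^{-2}(|M(p)|^2+1)$. As $\|M\one_a\|\lesssim1$, we obtain
$\|\one_a(R_\mu-M)\one_b\|\lesssim k^{-2}$. This proves part~1, and applying
$\SSS$ proves part~2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
Let $T=k^3$ in part~1 and $T=T_k$ in part~2, and put $\rho=(k^5T)^{1/2}$. We use
Theorem~\ref{thm:torus} with $\gamma+1$ in place of $\gamma$. It suffices to
find the limit of $f_k(t)=\EE\Phi(X_k(Tt)/\rho)$ for
$\widehat\Phi\in C_c^\infty$.

\paragraph{Step 1. Reduction to a trace.}
By isotropy, we may take $\Phi$ symmetric about the axis $e$, rotate $e$ to
$\omega$ and $\Phi$ to $\Phi_\omega$, and average over $\omega$. Duhamel's formula
with $\chi_L$ transfers the evolution to $\TT$, with error $O(Ttk/L)$ under (S0).
The periodization of $\Phi_\omega(x/\rho)$ has Fourier coefficients
$(\rho/L)^3\widehat\Phi_\omega(q)$, where $q=\rho Q$ is bounded. Let
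$\varphi_{a,\omega}$ be the translate of $e^{ik\omega\cdot x}\varphi$ by $a$. By
stationarity, $f_k(t)$ equals, up to $o(1)$, the sum over $Q$ with weights
$(\rho/L)^3$ of
\begin{equation}\label{eq:trace}
L^{-3}\,\EE\tr\bigl(\beta_Qe^{iTtH}Ae^{-iTtH}\bigr),\qquad
\beta_Q=\iint\widehat\Phi_\omega(q)e^{-iQ\cdot a}
|\varphi_{a,\omega}\rangle\langle\varphi_{a,\omega}|\frac{\mathrm da\dd\omega}{4\pi},
\end{equation}
where $A=e^{iQ\cdot x}$. The weights have bounded sum.

\paragraph{Step 2. The Laplace transform.}
Integrate \eqref{eq:trace} against $\lambda e^{-\lambda t}\dd t$, and put
$\tau=\lambda/2T$. By Plancherel's identity, the result is
\[
\frac\tau\pi\int L^{-3}\,\EE\tr\bigl(\beta_QG^*AG\bigr)\dd E,
\qquad G=(H-E-i\tau)^{-1}.
\]
Since $\EE\|(H-k^2)\varphi_{a,\omega}\|^2\lesssim k^2$, the energies outside
$\mathcal I=[k^2-nk,k^2+nk]$ contribute $O(n^{-2})+o(1)$. For $E\in\mathcal I$ we
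apply Theorem~\ref{thm:torus} at momentum $\sqrt E$. The operator $\beta_Q^*$ has
a symbol of $*$-norm $O(k^{-2}\|1\|)$. On the shell $|p|=\sqrt E$, this symbol
equals
\[
k^{-2}e^{iQ\cdot x}\Bigl(\overline{\widehat\Phi_\omega(q)}\,\frac1{4\pi}
\int_{\R^2}|\widehat\varphi(q',\sqrt E-k)|^2\dd q'+o(1)\Bigr).
\]
By \eqref{eq:shell1}, we may replace the symbol by the projection of this
function onto $\cA$. Integrating over $E$ and letting $n\to\infty$, we find that
the Laplace transform of \eqref{eq:trace} equals
\[
\int\widehat\Phi_\omega(q)\,\phi_q(\omega)\frac{\mathrm d\omega}{4\pi}+o(1),
\]
provided that $e^{-iQ\cdot x}\sK e^{iQ\cdot x}\to\phi_q$ in $L^2(\mathbb S^2)$,
uniformly for bounded $q$ and $E\in\mathcal I$.

\paragraph{Step 3. The classical limits.}
Put $\nu=(T/k^3)^{1/2}$. At frequency $Q$, up to a factor $1+o(1)$ in $q$,
\[
\sK=\lambda\bigl(\lambda+\nu^2\,2k^3\Gamma\sC-2i\nu\,\omega\cdot q\bigr)^{-1}.
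\]
For fixed $l$, expansion of the Legendre polynomial in \eqref{eq:S0} gives
$\kappa_l:=2k^3\Gamma(1-\lambda_l)\to\kappa\,l(l+1)$. Recall that $\sK$ is a
contraction. If $\nu=1$, it follows that
$\phi_q=\lambda(\lambda-\kappa\Delta_{\mathbb S^2}-2i\omega\cdot q)^{-1}1$. This is
the Laplace transform of the characteristic function of $2\int_0^t\omega_s\dd s$.

If $\nu\to\infty$, apply $\lambda\sK^{-1}$ to
\[
1+\frac{2i\,\omega\cdot q}{\nu\kappa_1}
-\frac{4\bigl((\omega\cdot q)^2-|q|^2/3\bigr)}{\nu^2\kappa_1\kappa_2}.
\]
The result is $\lambda+4|q|^2/(3\kappa_1)+o(1)$. Hence
$\phi_q=\lambda/(\lambda+2|q|^2/(3\kappa))$, the Laplace transform of the required
Gaussian.

\paragraph{Step 4. Removal of the time average.}
Let $0\le s'\le s\le1$ and $\tau=1/(Ts)$. For real $E_1,E_2$,
\[
|e^{iTs'(E_1-E_2)}-1|^2\lesssim\int_{|E-E_1|\le\tau}
\tau\Bigl|\frac1{E_1-E-i\tau}-\frac1{E_2-E-i\tau}\Bigr|^2\dd E.
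\]
By Theorem~\ref{thm:torus}, \eqref{eq:shell1}, and Step~3 with $\lambda=2/s$, we
have $\tau\EE\|[G,A]\|_2^2\lesssim kL^3(s+o(1))$ for $E$ near $\mathcal I$. In an
eigenbasis of $H$, it follows that
\[
\EE\bigl\|\one_{\mathcal I}(H)\bigl(e^{iTs'H}Ae^{-iTs'H}-A\bigr)\bigr\|_2^2
\lesssim nk^2L^3(s+o(1)).
\]
Also $\|\beta_Q\|_2^2\lesssim L^3k^{-2}$ and
$\EE\|\beta_Q(1-\one_{\mathcal I}(H))\|_1\lesssim L^3/n$. Thus \eqref{eq:trace}
changes by $O(n^{-1}+\sqrt{ns})+o(1)$ between $t$ and $t+s'$, uniformly in $t$.
The functions $f_k$ are therefore asymptotically equicontinuous. By the
Arzel\`a--Ascoli theorem and uniqueness of the Laplace transform, they converge
pointwise to the stated limits.
\end{proof}

\subsection{A technical lemma}\label{sub:tech}
The following is the standard martingale form of the noncommutative Khintchine
inequality \cite{LP}.

\begin{lemma}\label{lem:ito}
Let $\mathrm dZ=\int\Xi_c\dd W_t(c)+\Phi\dd t$ take values in the
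Hilbert--Schmidt operators between two Hilbert spaces. Call
$\Xi'=\int\Xi_c^*\Xi_c\dd c$ and $\Xi''=\int\Xi_c\Xi_c^*\dd c$ its square
functions. For every integer $n\ge2$, the drift of $\|Z\|_{2n}^{2n}$ is at most
\begin{equation}\label{eq:ito}
C_n\|Z\|_{2n}^{2n-1}\|\Phi\|_{2n}
+C_n\|Z\|_{2n}^{2n-2}\bigl(\|\Xi'\|_n+\|\Xi''\|_n\bigr).
\end{equation}
Suppose that $\Phi=0$ and $Z_0=0$. If, up to a stopping time,
$\|\Xi'\|+\|\Xi''\|\le\theta^2/u$ and $\tr\Xi'\le k^C\theta^2$ with $\theta$
deterministic, then $\|Z\|\le k^{\delta/2}\theta$ up to that time with
overwhelming probability.
\end{lemma}
\begin{proof}
Passing to the self-adjoint dilation, we may take $Z$ and $\Xi_c$ self-adjoint.
In an eigenbasis of $Z$, Young's inequality gives
$|\tr(\Xi_cZ^j\Xi_cZ^{2n-2-j})|\le\tr(\Xi_c^2Z^{2n-2})$. It\^o's formula for
$\tr Z^{2n}$ and H\"older's inequality prove \eqref{eq:ito}. In the martingale
case, it follows that $\EE\|Z\|_{2n}^{2n}\le C_nk^C(\theta^2\log k)^n$. Apply
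Doob's inequality with $n$ large.
\end{proof}

\section{Appendices}
\subsection{The free resolvent}
Let $M'=(-\Delta-k^2-i\eta')^{-1}$ with $\eta'\ge\Gamma$, and let
$1\le r,r'\le k^2$. Then
\begin{equation}\label{eq:free1}
\|\one_{B(a,r)}M'\one_{B(b,r')}\|\lesssim\sqrt{rr'}/k,\qquad
\|\one_{B(a,r)}\varrho\|^2\lesssim(r/k)\log k.
\end{equation}
The first bound is the Agmon--H\"ormander estimate \cite{AH}. It is uniform in
the centers: on a part of the shell where $|p_j|\ge k/2$, one fixes the other
two momenta and uses that the one-dimensional kernel in $x_j$ is $O(1/k)$. The
kernel on $\R^3$ is bounded by $e^{-c_1|x|/k^2}/|x|$, so periodization is
harmless. The second bound follows because $\varrho^2\lesssim\sum\im M'$, summed
over dyadic $\eta'\ge k^{-1+4\delta}$.

Up to an exponentially small error, $\SSS[M]$ is the Fourier multiplier
\begin{equation}\label{eq:mu0}
\int_0^\infty(v*v)(r)\,e^{ik'r}\frac{\sin|p|r}{|p|}\dd r,\qquad
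k'=(k^2+i\Gamma u_0)^{1/2}=k+O(k^{-2}).
\end{equation}
It is $O(1/k)$ by \eqref{eq:free1}. So are its derivatives, because its kernel
has compact support. At $|p|=k$ it equals $i\Gamma+O(k^{-2})$, by an integration
by parts and the identity $\Gamma=k^{-1}\int_0^\infty(v*v)(r)\sin^2kr\dd r$. Hence
\begin{equation}\label{eq:free2}
|\partial^\alpha D_0(p)|\lesssim_\alpha k^{-1},\qquad
|D_0(p)|\lesssim k^{-2}(1+|p^2-k^2|)/|h(p)|.
\end{equation}
Finally, $\im M(p)$ is a Lorentzian of width $\asymp k^{-2}$ in $|p|$, and the
lattice spacing is far smaller. For a $C^1$ function $\Phi$, therefore,
\begin{equation}\label{eq:free3}
\Bigl|L^{-3}\sum_p\Phi(p)\im M(p)-\frac k{16\pi^2}\int\Phi(k\omega)\dd\omega\Bigr|
\lesssim k^{-2}\sum_\square\sup_\square\frac{|\Phi|+|\nabla\Phi|}{|h|^2},
\end{equation}
where $\square$ runs over unit cubes in momentum space.

\subsection{Local factorization of symbols}
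\begin{lemma}\label{lem:fact}
The families $v_c\Op(m)$, $[v_c,A]$, and, under \textup{(S0)}, $[v_cV_t,A]$ can be
written as $w_cY_cw_ch$ and also as $hw_cY_cw_c$. In the three cases,
\[
\|Y\|\lesssim k^{1/2}\|m\|_*,\qquad\|Y\|\lesssim k^{1/2}\|\Lambda f\|,\qquad
\|Y\|\prec k^{1/2}\|\Lambda f\|.
\]
The first assertion also holds for $\Op(m)v_c$. If $m$ does not depend on $x$,
then $\|Y_c\|_2$ does not depend on $c$.
\end{lemma}
Integration in $c$ gives corresponding representations of $\Op(m)$ and $[V_t,A]$.
\begin{proof}
The kernel of $[v_c,A]h^{-1}$ is the periodization of
$\sum_Qe^{iQ\cdot c}K_Q(x-c,y-c)$. For incoming momentum $p$ and outgoing
momentum $p+Q+q$, the Fourier transform of $K_Q$ is
\[
\widehat v(q)\bigl(f_Q^\sharp(p+Q/2)-f_Q^\sharp(p+q+Q/2)\bigr)/h(p).
\]
Different $Q$ are orthogonal after integration in $c$. The two weights
$w_c^{-1}$ amount to at most eight momentum derivatives, and periodization is
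bounded in these weighted $L^2$ norms. Plancherel's identity, the rapid decay
of $\widehat v$, and \eqref{eq:der} give the second bound. The first is the same
with $m_Q(p+Q/2)$ in place of the difference. Moving $h$ to the left costs a
power of $1+|q|$. For the third bound, expand $v_cV_t$ in a Fourier series on a
cube around $c$, multiplied by a fixed smooth cutoff. The coefficients are
$\prec(1+|j|)^{-n_0}$, and the preceding argument applies to the $j$th term with
a loss polynomial in $j$.
\end{proof}

\subsection{The initial values}
\begin{lemma}\label{lem:init}
At $t=0$ we have $1-\sW\approx\sK_0$,
$\|P^+\|+\|(1-\Pi)\widetilde P\|\le\vartheta$, and
$\|(1-\Pi)\sx f\|\le\vartheta|f|_0$.
\end{lemma}
\begin{proof}
All these operators preserve the spatial frequency $Q$. Here $\eta\asymp1/k$.
Put $M_\pm=M(p\pm Q/2)$.

\paragraph{1. The form $\sW$.}
With $d=2p\cdot Q$, the form is the sum of $\overline{g_Q^\sharp}f_Q^\sharp$ against
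\[
\eta\overline{M_+}(M_+-M_-)=\tfrac12(\im M_+-\im M_-)
+\eta|M_+M_-|^2\bigl(\tfrac12d^2-i\eta d\bigr).
\]
The first term gives $\frac12\tr(\im M\,[A,\beta])\approx0$ by \eqref{eq:shell5}.
In the second, use the radial variable $y=p^2+Q^2/4-k^2$. If $d$ and the
Jacobian are frozen at $|p|=k$, the radial integral gives exactly
$(d^2-2i\eta d)/(d^2+4\eta^2)=1-\sK_0$.

For $|y|\le k^{1/2}$, freezing causes a relative error
$O((|y|+Q^2)k^{-2}(1+|d|/\eta))$, and the mean of $|y|$ is $O(\eta+|d|)$. The
region $|y|>k^{1/2}$ contributes $O(Q^2)$ to the real part and $O(|Q|/k)$ to the
imaginary part. Lattice errors are smaller. Thus the real part has relative
error $\vartheta$ plus $O(Q^2)$, which is admissible. The error from the
imaginary part is $O(|Q|/k)\|f_Q\|\|g_Q\|$. By parity, it vanishes when $f_Q$ and
$g_Q$ are both constant in $\omega$. Since
$\|f-f_{\rm av}\|\lesssim k\|\Lambda f\|$, it is
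$O(r_0^{-1})\|\Lambda f\|\|\Lambda g\|$.

\paragraph{2. The operator $P^+$.}
The map $\SSS$ multiplies kernels by $(v*v)(x-y)$, which has compact support.
It is therefore enough to bound the inverse Fourier transform of $M(p)M(p+Q)$
uniformly. We have
\[
M(p)M(p+Q)=\int_0^1\bigl((p+sQ)^2-z_s\bigr)^{-2}\dd s,\qquad
z_s=k^2+i\eta-s(1-s)Q^2.
\]
The kernel of $(p^2-z)^{-2}$ is $ie^{i\sqrt z|x|}/(8\pi\sqrt z)$. Hence
$\|P^+\|\lesssim\sup_Q\int_0^1|z_s|^{-1/2}\dd s\lesssim k^{-1}\log k$.

\paragraph{3. The frequencies $|Q|>1/r_0$.}
For a Hilbert--Schmidt operator $Y$, consider
$\ip{w_0e^{ip'\cdot x}}{Yw_0e^{ip\cdot x}}$ as a function of $(p',p)$. By
Sobolev's inequality, the squared suprema of this function and of its gradient
over unit cubes have sum $O(\|Y\|_2^2)$. At frequency $Q$, it follows that
$\|\widetilde P\|\lesssim\sup_\square\int_\square|M_+M_-|\dd p$.

Let $y_0=k^{-24/25}$. Where one of the two energies differs from $k^2$ by more
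than $y_0$, Cauchy--Schwarz bounds the integral by $C(ky_0)^{-1/2}$. On the rest
of the cube, $|p\cdot Q|\le y_0$. This set meets each sphere
$|p-Q/2|=\mathrm{const}$ in an area $O(y_0r_0)$. Indeed, for $|Q|\le k$ the slab
is transversal to the sphere, and for $|Q|>k$ the whole spherical zone has area
$O(y_0)$. The contribution is thus $O(k^2(y_0/k)y_0r_0)$. Both bounds are
$O(k^{-1/50})$.

\paragraph{4. The frequencies $|Q|\le1/r_0$.}
It suffices to prove $\|(1-\Pi)\loc(M^*Z)\|\le\vartheta\|Z\|_2$ for every $Z$
with such momentum transfers. We then take $Z=(\int w_cY_cw_c\dd c)M$ and
$Z=\sqrt\eta\,[M,A]$. The family $\loc(M^*Z)$ is a superposition of the operators
\[
|\sqrt{v_a}e^{i(p+Q)\cdot(x-a)}\rangle\langle\sqrt{v_a}e^{ip\cdot(x-a)}|,
\]
with coefficients $L^{-3}e^{iQ\cdot a}\overline{M(p+Q)}Z(p+Q,p)$. We estimate
changes of it by duality, using the Sobolev bound of Step~3 and
$\int_\square|M|^2\lesssim1$.

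Discard the momenta with $||p+Q|-k|>1/k$. There $\int_\square|M|^2\lesssim1/k$,
so this costs $O(k^{-1/2})\|Z\|_2$. Spread each remaining lattice point over its
cell, and replace both $p$ and $p+Q$ by $kp/|p|$. This costs
$O(r_0^{-1})\|Z\|_2$. The result is $\iota\phi$ for a function $\phi$ on the
shell, and Cauchy--Schwarz in $|p|$ gives $\|\phi\|\lesssim\|Z\|_2$. Finally,
$\|(1-\Pi)\iota\phi\|\le\eps^{1/8}\|\phi\|$ by the definition of $\cA$.
\end{proof}

\end{document}
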